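# The Hartman–Grobman theorem for semilinear parabolic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a semilinear parabolic equation with compact resolvent is topologically conjugate to its linearization near a hyperbolic equilibrium if and only if it has backward uniqueness there. The phase space is a Banach space, and no spectral gap, nonresonance, self-adjointness or stability is assumed. In particular, the theorem holds at every hyperbolic steady state of the Navier–Stokes equations in any bounded two- or three-dimensional domain. We also prove the corresponding reduction principle at nonhyperbolic equilibria, classify hyperbolic equilibria by their Morse index, and linearize the unforced Navier–Stokes flow on the 2-torus on arbitrarily large balls.

## 1. Introduction

### Setting

We work in Henry's framework [He]. Let $A$ be a sectorial operator with compact resolvent on an infinite-dimensional real Banach space $Y$. Let $X=Y^\alpha$, $0\le\alpha<1$, be a fractional power space. After an equilibrium is moved to the origin, a semilinear equation with principal part $A$ and $C^1$ nonlinearity takes the form

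$$u'=Lu+F(u).\tag{1}$$

Here $L+A\in\mathcal L(X,Y)$, and $F$ is a $C^1$ map from a neighbourhood of $0$ in $X$ to $Y$, with $F(0)=0$ and $DF(0)=0$. Solutions are mild solutions, continuous in $X$.

Write $X=X_0\oplus X_1$, with projections $\Pi_0,\Pi_1$, according to the parts of the spectrum of $L$ in $\{\operatorname{Re}\ge0\}$ and $\{\operatorname{Re}<0\}$. The space $X_0$ is finite-dimensional. The equilibrium is *hyperbolic* if $L$ has no spectrum on the imaginary axis. In that case $\dim X_0$ is its *Morse index*.

Two equations are *locally conjugate* if there is a norm homeomorphism $H:U\to U'$ between open neighbourhoods of $0$, with $H(0)=0$, such that a curve $u:[0,T]\to U$ solves the first equation exactly when $H\circ u$ solves the second. *Backward uniqueness* is the following property.

**(BU)** There is a neighbourhood of $0$ such that any two solutions that stay in it on $[0,T]$ and agree at time $T$ coincide.

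### Previous results

The theorem of Grobman and Hartman [Gr, Ha] extends to invertible dynamics in Banach spaces [Pu, HP]. These proofs run the dynamics backwards, which is impossible for (1).

For general noninvertible systems, invariant foliations give partial linearizations [AG, CLL, CHT]. For (1) they linearize finite-dimensional factors. Buza [Bu] uses such factors to construct Koopman eigenfunctions for Navier–Stokes, and points out that a general Hartman–Grobman theorem is not available for unbounded generators.

Conjugacies on a full neighbourhood were known in special cases:

- Lu [Lu] and Bates–Lu [BL] treated several one-dimensional equations, using growing spectral gaps.
- Liu, Lu and Shi [LLS] recently treated the zero solution of the unforced Navier–Stokes equations on $\mathbb T^3$, in $H^s$ with $s>7/2$. Their proof uses the Foias–Saut normalization and the structure of the transport term.
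- As described in the introduction of [LLS], the same authors have treated two-dimensional semilinear equations, using planar spectral asymptotics. They have also treated reaction–diffusion equations without derivative loss on tori of any dimension.

### New results

We settle the problem for the whole class (1).

**Theorem A.** *If $0$ is hyperbolic, then (1) is locally conjugate to $u'=Lu$ if and only if (BU) holds.*

**Theorem B.** *Let $0$ be any equilibrium. There is a local centre-unstable manifold, parametrized by a Lipschitz map $w:X_0\to X$, such that (1) is locally conjugate to the decoupled system*
$$\xi'=L\xi+\Pi_0F(w(\xi)),\qquad x'=Lx,\qquad(\xi,x)\in X_0\times X_1,$$
*if and only if (BU) holds.*

In both theorems $H-\mathrm{id}$ can be taken to have relatively compact range. If $X_0=0$, the neighbourhoods can be taken positively invariant. Theorem B is the parabolic form of Shoshitaishvili's reduction principle [Sh].

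**Corollary C.** *The conjugacies of Theorems A and B exist whenever $F$ is real analytic. They exist at the corresponding steady states of the following equations:*

1. *the Navier–Stokes equations with any time-independent force in any bounded domain of $\mathbb R^2$ or $\mathbb R^3$, with Dirichlet conditions, in $H^1$;*
2. *the Navier–Stokes equations with any time-independent force on $\mathbb T^n$, $n=2,3$, in $H^s$ for every $s>n/2-1$;*
3. *systems $u_t=\mathsf D\Delta u+f(x,u,\nabla u)$, with $\mathsf D$ symmetric positive definite and $f\in C^1$, in smooth bounded domains of any dimension, with Dirichlet or Neumann conditions.*

The main theorem of [LLS] is the case of item 2 with $n=3$, zero force, zero steady state and $s>7/2$.

**Corollary D.** *Consider two equations (1) with the same $A$ and $\alpha$, both hyperbolic and satisfying (BU). They are locally conjugate if and only if their Morse indices are equal.*

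**Theorem E.** *Let $S_t$ be the unforced Navier–Stokes semiflow on the space $V$ of mean-zero divergence-free $H^1$ fields on $\mathbb T^2$. For every $b>0$ there is a homeomorphism $H$ of $\{\|\nabla u\|_{L^2}<b\}$ onto an open subset of $V$ such that $HS_t=e^{\nu t\Delta}H$ for all $t\ge0$.*

Theorem A also gives an exact Koopman linearization. If $\ell$ is a left eigenvector of $L$, then $\ell\circ H$ is a continuous Koopman eigenfunction. All these functions are components of a single change of variables, and the full state is recovered by $u(t)=H^{-1}(e^{tL}H(u(0)))$ while the solution stays in $U$. We claim no regularity of $H$ beyond continuity.

### Method

The range of a time-$\tau$ map is compact, and in infinite dimensions every deformation of a compact set can be imitated by an ambient isotopy (Section 3). This is a variant of Klee's trick [Kl] and Anderson's homeomorphism extension theorem [An].

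Applying it once for each time step gives a homeomorphism that almost conjugates two semiflows (Section 4). A back-and-forth argument, modelled on Elliott's approximate intertwining [El], then makes the conjugacy exact (Section 2). Sections 5–7 apply this to differential equations.

## 2. A conjugacy theorem on a compact box

In Sections 2–5, $X$ denotes any infinite-dimensional real Banach space with a $C_0$-semigroup $T_t$ such that $\|T_t\|\le e^{-ct}$ for some $c>0$, and $T_t$ is compact and injective for $t>0$. Such a space is separable. In Section 6 it will be $X_1$.

Let $\hat X\supset X$ be the Fréchet space obtained by completing $X$ in the family of norms $\|T_tx\|$, $t>0$. Each $T_t$ with $t>0$ extends to a continuous map $\hat X\to X$, which is injective by the semigroup law. The map $(t,x)\mapsto T_tx$ is continuous into $\hat X$ for $t\ge0$, and into $X$ for $t>0$. Since $T_t=T_{t/2}T_{t/2}$, a set on which every $\|T_t\cdot\|$ is bounded is relatively compact in $\hat X$.

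A **box** is a set $P=\{x\in\hat X:p_j(x)\le1\text{ for all }j\ge0\}$, where the $p_j$ are continuous seminorms, such that:

- $P$ is compact;
- $P^\circ=\{x\in X:p_j(x)<1\text{ for all }j\}$ is open in $X$;
- $E_\infty=\{x\in X:p_j(x)=0\text{ for all large }j\}$ is dense in $X$.

Fix a box, a continuous flow $\vartheta$ on a metric space $\Xi$, and a compact set $\Omega\subset\Xi$. Put $M=\Omega\times P$ and $M^\circ=\Omega\times P^\circ$. The metric
$$d((\xi,x),(\xi',x'))=d_\Xi(\xi,\xi')+\|T_1(x-x')\|$$
is continuous on $\Omega\times\hat X$, so it defines the topology of the compact set $M$.

For $z=(\xi,x)$ and $e\in X$, write $z+e=(\xi,x+e)$. Let $\mathcal R$ be the set of pairs $(a,b)\in M^2$ with $b=a+e$ for some $e\in X$, and write $b-a=e$. Give $\mathcal R$ the metric $d(a,a')+\|e-e'\|$. Its diagonal is compact. For maps, put $\|f-g\|=\sup_z\|fz-gz\|$.

Let $\mathcal D$ be the closed set of $(t,\xi,x)\in[0,\infty)\times M$ such that $\vartheta_s\xi\in\Omega$ for $0\le s\le t$. An **admissible semiflow** is a map $\varphi:\mathcal D\to M$ with $\varphi_0=\mathrm{id}$ and $\varphi_{t+s}=\varphi_t\varphi_s$ such that:

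- **(S1)** $\varphi_t(\xi,x)=(\vartheta_t\xi,\ T_tx+r(t,\xi,x))$, where $r:\mathcal D\to X$ is continuous for the norm of $X$;
- **(S2)** for $t>0$, $\varphi_t$ is injective and takes values in $M^\circ$;
- **(S3)** $\|\varphi_t(\xi,x)-\varphi_t(\xi,x')\|\to0$ as $t\to\infty$, uniformly in $\xi,x,x'$.

*Convention.* Formulas containing $\varphi_tz$ are asserted, and suprema are taken, only where they are defined. An empty supremum is $0$. Whether $\varphi_tz$ is defined depends only on $t$ and $\xi$, and all our homeomorphisms preserve $\xi$.

Let $\mathcal G$ be the group of homeomorphisms $g$ of $M$ such that $z\mapsto gz-z$ is a continuous map $M\to X$. Let $\mathcal G_0$ be the subgroup with $g(M^\circ)=M^\circ$. The following facts are immediate from the definitions.

- Elements of $\mathcal G$ act continuously on $\mathcal R$. So do admissible semiflows, jointly in $t$. By compactness of the diagonal, $\|ga-gb\|\to0$ uniformly as $\|a-b\|\to0$.
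- If $\varphi$ is admissible and $g\in\mathcal G_0$, then $g\varphi g^{-1}$ is admissible.
- For $t>0$, $\varphi_t$ is continuous into $\Omega\times X$, so its range is norm compact.
- If $\varphi$ and $\psi$ are admissible, then $\operatorname{dist}(\varphi,\psi):=\sup_t\|\varphi_t-\psi_t\|$ is finite, and $\|\varphi_t-\psi_t\|\to0$ as $t\to0$.

**Theorem 2.1.** *Let $\varphi,\psi$ be admissible and let $\varepsilon>0$. There is $h\in\mathcal G$ with $h\varphi_t=\psi_th$ for all $t$ and $\|h-\mathrm{id}\|\le\operatorname{dist}(\varphi,\psi)+\varepsilon$.*

We deduce this from its approximate version, which is proved in Section 4.

**Proposition 2.2.** *Let $\varphi,\psi$ be admissible and let $\delta>0$. There is $G\in\mathcal G_0$ with*
$$\|G-\mathrm{id}\|\le\operatorname{dist}(\varphi,\psi)+3\delta,\qquad\sup_t\|G\varphi_t-\psi_tG\|\le12\delta.$$

*Proof of Theorem 2.1.* Let $\varphi^j$ be $\varphi$ for even $j$ and $\psi$ for odd $j$. Put $\varepsilon_j=2^{-j-3}\varepsilon$. We construct $f_j\in\mathcal G_0$ and $\delta_j>0$ with
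$$\sup_t\|f_j\varphi^j_t-\varphi^{j+1}_tf_j\|<\delta_j,\tag{2}$$
starting from $f_0=\mathrm{id}$ and $\delta_0=\operatorname{dist}(\varphi,\psi)+\varepsilon/2$.

Given $f_j$, choose $\delta_{j+1}\in(0,\varepsilon_j]$ such that $\|a-b\|\le\delta_{j+1}$ implies $\|f_ja-f_jb\|\le\varepsilon_j$. The semiflow $\chi=f_j\varphi^jf_j^{-1}$ is admissible, and $\operatorname{dist}(\varphi^{j+1},\chi)<\delta_j$. Proposition 2.2 gives $G$ with $\|G-\mathrm{id}\|\le\delta_j$ and with $\sup_t\|G\varphi^{j+1}_t-\chi_tG\|$ as small as we wish. By uniform continuity of $f_j^{-1}$, we can thus arrange that $f_{j+1}=f_j^{-1}G$ satisfies (2) at index $j+1$.

By construction $\|f_jf_{j+1}-\mathrm{id}\|\le\delta_j$. Therefore
$$\|f_{j+2}-f_j\|\le\|f_{j+2}-f_jf_{j+1}f_{j+2}\|+\|f_jf_{j+1}f_{j+2}-f_j\|\le\delta_j+\varepsilon_j.$$
The right sides sum to at most $\operatorname{dist}(\varphi,\psi)+\varepsilon$. So $f_{2j}\to h$ and $f_{2j+1}\to h'$ uniformly, where $h,h':M\to M$ differ from the identity by continuous maps into $X$. Passing to the limit gives $hh'=h'h=\mathrm{id}$ and $h\varphi_t=\psi_th$. ∎

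## 3. Imitating a homotopy by an isotopy

An **isotopy** is a family $g_s\in\mathcal G_0$, $0\le s\le1$, such that $g_0=\mathrm{id}$ and $g_sz-z\in X$ is jointly continuous in $(s,z)$.

For a family of maps $\Theta_s$ into $M$, let $\Gamma(\Theta)$ consist of the diagonal of $\mathcal R$ and all pairs $(\Theta_sk,\Theta_{s'}k)$. For isotopies, and for the homotopies below, this is a compact subset of $\mathcal R$.

**Lemma 3.1.** *Let $K$ be a compact metric space. Let $\Theta_s(k)=(\xi(k),x_s(k))\in M^\circ$ be continuous from $[0,1]\times K$ to $\Omega\times X$, with $\Theta_0$ injective. For every $\gamma>0$ there is an isotopy $g$ such that $\|g_1\Theta_0-\Theta_1\|<\gamma$ and $\Gamma(g)$ lies in the $\gamma$-neighbourhood of $\Gamma(\Theta)$.*

*Proof.* We first write a tiny label on each point of $K$, in directions that $K$ hardly uses. We then move points according to their labels.

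We may assume that $K$ is nonempty, and we identify $k$ with $\Theta_0k$. Fix $0<\varepsilon<\gamma/15$ so small that the $4\varepsilon$-neighbourhood in $X$ of the compact set $\{x_s(k)\}$ lies in $P^\circ$.

*Step 1: finitely many paths.* Choose $d$-Lipschitz functions $\lambda_1,\dots,\lambda_m:\Omega\times\hat X\to[0,1]$ that sum to $1$ on $K$ and satisfy
$$\lambda_i(k)\lambda_i(k')>0\ \Longrightarrow\ \|x_s(k)-x_s(k')\|<\varepsilon\quad\text{for all }s.\tag{3}$$
Discard those that vanish on $K$, and pick $k_i$ with $\lambda_i(k_i)>0$. Choose piecewise linear paths $v_i:[0,1]\to E_\infty$, with $v_i(0)=0$, within $\varepsilon$ of $x_s(k_i)-x_0(k_i)$. Then
$$\Big\|k+\sum_i\lambda_i(k)v_i(s)-\Theta_sk\Big\|<3\varepsilon.\tag{4}$$
Let $E\subset E_\infty$ be the finite-dimensional span of these paths.

*Step 2: room for labels.* For every $\nu>0$ there are vectors $b_1,\dots,b_m\in E_\infty$ and continuous linear functionals $\mu_1,\dots,\mu_m$ on $\hat X$ such that
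$$\mu_i|_E=0,\qquad\mu_i(b_j)=\delta_{ij},\qquad\|b_i\|\le\nu,\qquad|\mu_i|\le\nu\text{ on }x_0(K).$$

To see this, choose a finite-dimensional $E'$ with $E\subset E'\subset E_\infty$ such that $x_0(K)$ lies within $\nu^2/4$ of $E'$. The space $E_\infty/E'$ is infinite-dimensional. Take an Auerbach basis of an $m$-dimensional subspace of it, and extend the coordinate functionals to $X/E'$ by Hahn–Banach. Lift the basis to vectors of norm at most $2$, and rescale. This gives vectors $b_i$ with $\|b_i\|\le\nu$ and biorthogonal functionals $\mu_i'\in X^*$ with $\|\mu_i'\|\le2/\nu$ and $\mu_i'|_{E'}=0$. Thus $|\mu_i'|\le\nu/2$ on $x_0(K)$.

Let $\pi$ be a continuous projection of $\hat X$ onto $E''=E+\operatorname{span}\{b_j\}$, and set
$$\mu_i=\mu_i'\circ\big(\pi+T_t(1-\pi)\big).$$
This functional is continuous on $\hat X$ and equals $\mu_i'$ on $E''$. It tends to $\mu_i'$ uniformly on $x_0(K)$ as $t\to0$, so a small $t>0$ works.

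*Step 3: a vector field.* For $z=(\xi,x)$, write $\mu_i(z)=\mu_i(x)$ and define
$$V_s(z)=\sum_i\lambda_i(z)b_i\quad(-1\le s<0),\qquad V_s(z)=\sum_i\mu_i(z)\dot v_i(s)\quad(0\le s\le1).$$
Let $\zeta_sk$ be the integral curve with $\zeta_{-1}k=k$.

During $[-1,0]$ it moves by at most $m\nu$. Hence
$$\mu_i(\zeta_0k)=\mu_i(k)+\int_{-1}^0\lambda_i(\zeta_sk)\,ds=\lambda_i(k)+O(\nu),$$
with a constant depending only on Step 1. During $[0,1]$ the $\mu_i$ are conserved, so
$$\zeta_sk=\zeta_0k+\sum_i\mu_i(\zeta_0k)v_i(s).$$
Write $s^+=\max(s,0)$. By (4), we can fix $\nu$ so small that
$$\|\zeta_sk-\Theta_{s^+}k\|<4\varepsilon,\qquad|\mu_i(\zeta_0k)-\lambda_i(k)|<\frac1{2m},\qquad3m\nu<\varepsilon.\tag{5}$$
In particular, all points $\zeta_sk$ lie in $M^\circ$.

*Step 4: cutting off.* For $\gamma'>0$, multiply $V_s$ by
$$\chi_s(z)=\big(1-d(z,\zeta_sK)/\gamma'\big)^+.$$
The resulting field takes values in $E''$. It is continuous in $z$, piecewise continuous in $s$, and locally Lipschitz along each affine space $z+E''$.

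Choose $j_0$ such that $p_j|_{E''}=0$ for $j>j_0$. These $p_j$ are constant along integral curves. The compact set $\{z\in M:\max_{j\le j_0}p_j=1\}$ is disjoint from the compact set $\bigcup_s\zeta_sK$, so the field vanishes on it when $\gamma'$ is small.

By uniqueness for ODEs, $M$ and $M^\circ$ are then invariant in both time directions. By continuous dependence, the flow $g_s$ from time $-1$ to time $s$ is an isotopy, after reparametrizing $[-1,1]$. Moreover $g_sk=\zeta_sk$, so (5) gives the first assertion.

*Step 5: the other orbits.* Consider a pair $(g_sz,g_{s'}z)$ of distinct points, with $s,s'\in[0,1]$. Their difference lies in $E$. An orbit is stationary while $\chi$ vanishes on it, so both points are within $d$-distance $\gamma'$ of $\bigcup_{0\le t\le1}\zeta_tK$.

The set $\{(a,b)\in\mathcal R:b-a\in E\}$ is compact. Hence, for small $\gamma'$, every pair as above is within $\varepsilon$ of a pair
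$$(\zeta_tk,\zeta_{t'}k')\quad\text{with }t,t'\in[0,1]\text{ and }\zeta_{t'}k'-\zeta_tk\in E.$$
For such a pair, $\xi(k)=\xi(k')$ and $\mu_i(\zeta_0k)=\mu_i(\zeta_0k')$ for all $i$. Choose $i$ with $\lambda_i(k)\ge1/m$. Then $\lambda_i(k')>0$ by (5). By (3) and (5), the pair is within $13\varepsilon$ of $(\Theta_tk,\Theta_{t'}k)$.

Finally, for arbitrary $s,s'\in[-1,1]$, the pair $(g_sz,g_{s'}z)$ is within $3m\nu<\varepsilon$ of $(g_{s^+}z,g_{s'^+}z)$. Thus $\Gamma(g)$ lies within $15\varepsilon<\gamma$ of $\Gamma(\Theta)$. ∎

## 4. Proof of Proposition 2.2

Put $\eta=\operatorname{dist}(\varphi,\psi)$. For $(a,b)\in\mathcal R$ and $u\ge0$, define
$$\varrho_u(a,b)=\sup_{t\ge u}\|\psi_ta-\psi_tb\|,\qquad\varrho=\varrho_0.$$
These functions satisfy the triangle inequality, and
$$\|a-b\|\le\varrho(a,b),\qquad\varrho_u(\psi_ta,\psi_tb)=\varrho_{u+t}(a,b)\le\varrho(a,b).$$
By (S3), $\sup\varrho_u\to0$ as $u\to\infty$. Since $\mathcal D$ is closed, it follows that each $\varrho_u$ is upper semicontinuous on $\mathcal R$. So strict upper bounds on $\varrho_u$ are open conditions, and $\varrho(a,b)\to0$ uniformly as $\|a-b\|\to0$.

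Choose $\tau>0$ such that
$$\|a-b\|\le\sup_{t\le\tau}\|\varphi_t-\psi_t\|\ \Longrightarrow\ \varrho(a,b)<\delta.\tag{6}$$
Choose positive integers $m$, and then $N$, with
$$\sup\varrho_{m\tau}\le\delta,\qquad\sup\varrho_{(N-1)\tau}\le\delta/m.$$
Put $\kappa=\delta/(2mN^2)$ and $\theta_j=\min(\delta,\sup\varrho_{j\tau})$. Let $M_\tau$ be the compact set on which $\varphi_\tau$ is defined.

### The induction

Set $G_0=\mathrm{id}$, and $U_n=M$ for $n\le0$. For $1\le n\le N$ we construct isotopies $g^n$, maps $G_n=G_{n-1}g^n_1$, and open sets $U_n\subset M$ with the four properties below. The set $U_n$ will be a thin neighbourhood of the points that have a past of length $n\tau$.

**(a$_n$)** For all $z\in M_\tau$,
$$\varrho(G_n\varphi_\tau z,\psi_\tau G_{n-1}z)<\kappa.$$

**(b$_n$)** For $(a,b)\in\Gamma(g^n)$ and $0\le j\le N-n$,
$$\varrho_{j\tau}(G_{n-1}a,G_{n-1}b)<\theta_{j+n-1}+2n\kappa.$$
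Moreover, $\varrho(G_{n-1}a,G_{n-1}b)<2n\kappa$ unless $a\in U_{n-1}$.

**(c$_n$)** For $z\in\overline U_n$, $0\le t\le\tau$ and $0\le j\le N-n$,
$$\varrho(G_n\varphi_tz,\psi_tG_nz)<\delta+2n\kappa,\qquad\|\psi_{j\tau}G_nz-\varphi_{j\tau}z\|<\eta+(n+1)\kappa.$$

**(d$_n$)** $\varphi_\tau(\overline U_{n-1})\subset U_n$, and for $0\le t\le\tau$,
$$\varphi_t(\overline U_n)\subset U_{n-1},\qquad\varphi_t^{-1}(\overline U_n)\subset U_{n-2}.$$

Properties (c$_0$) and (d$_0$) hold by (6) and the definitions. Suppose that the construction is complete up to some $n$ with $0\le n<N$.

*Choice of $g^{n+1}$.* Apply Lemma 3.1 on $K=M_\tau$ to
$$\Theta_s=(1-s)\varphi_\tau+s\psi_\tau\quad\text{if }n=0,\qquad\Theta_s=\varphi_\tau g^n_s\quad\text{if }n\ge1.$$
The hypotheses hold by (S1), (S2) and the convexity of $P^\circ$. In both cases $\Theta_0=\varphi_\tau$.

On $M_\tau$ we have $\varrho(G_n\Theta_1z,\psi_\tau G_nz)<\kappa$. This is trivial for $n=0$, and for $n\ge1$ it is (a$_n$) at the point $g^n_1z$. By compactness, (a$_{n+1}$) holds if $\gamma$ is small.

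The conditions in (b$_{n+1}$) define an open subset of $\mathcal R$ that contains the diagonal and does not depend on $g^{n+1}$. It therefore suffices to check them on $\Gamma(\Theta)$ and take $\gamma$ small. For $n=0$ they follow from (6).

For $n\ge1$, the pairs to check are $(\varphi_\tau a,\varphi_\tau b)$ with $(a,b)\in\Gamma(g^n)$. By (a$_n$),
$$\varrho_{j\tau}(G_n\varphi_\tau a,G_n\varphi_\tau b)<2\kappa+\varrho_{(j+1)\tau}(G_{n-1}a,G_{n-1}b).$$
By (d$_n$), $\varphi_\tau a\notin U_n$ implies $a\notin U_{n-1}$. Both conditions now follow from (b$_n$).

*Choice of $U_{n+1}$.* Let $z'=\varphi_\tau z$ with $z\in\overline U_n$, and let $0\le t\le\tau$. By (a$_{n+1}$),
$$\varrho(G_{n+1}\varphi_tz',\psi_tG_{n+1}z')<2\kappa+\varrho(G_n\varphi_tz,\psi_tG_nz),$$
$$\|\psi_{j\tau}G_{n+1}z'-\varphi_{j\tau}z'\|<\kappa+\|\psi_{(j+1)\tau}G_nz-\varphi_{(j+1)\tau}z\|.$$
So, by (c$_n$), $z'$ satisfies the inequalities in (c$_{n+1}$).

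By (d$_n$), $\varphi_tz'=\varphi_\tau\varphi_tz\in U_n$. If $z'=\varphi_ty$, then injectivity gives $y=\varphi_{\tau-t}z$, and this point lies in $U_{n-1}$.

Each of these conditions on $z'$ fails only on a closed subset of $M$, because $\mathcal D\cap\{t\le\tau\}$ is compact. Let $U_{n+1}$ be an open neighbourhood of the compact set $\varphi_\tau(\overline U_n)$ whose closure avoids these closed sets. Then (c$_{n+1}$) and (d$_{n+1}$) hold.

### The estimates

Put $G=G_N$. Let $n(z)$ be the largest $n\le N$ with $z\in U_n$. By (d),
$$n(\varphi_tz)\le n(z)+2\qquad(0\le t\le\tau).$$

Apply (b$_i$) to the pair $(z,g^i_1z)$. It shows that $\varrho(G_{i-1}z,G_iz)$ is always at most $\delta+2N\kappa$, and is at most $2N\kappa$ if $i>n(z)+1$. Since $2N^2\kappa\le\delta$, summing over $i>n(z)$ gives
$$\varrho(Gz,G_{n(z)}z)\le2\delta,\qquad\varrho(G\varphi_tz,G_{n(z)}\varphi_tz)\le4\delta\quad(0\le t\le\tau).$$
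Together with (c$_{n(z)}$), this yields $\|Gz-z\|\le\eta+3\delta$ and
$$\varrho(G\varphi_tz,\psi_tGz)\le8\delta\qquad(0\le t\le\tau).\tag{7}$$

At time $\tau$ we have a better bound. By (a$_N$) and (b$_N$),
$$\varrho(G\varphi_\tau z,\psi_\tau Gz)\le\kappa+\varrho(G_{N-1}z,G_Nz)\le\kappa+\theta_{N-1}+2N\kappa\le3\delta/m.\tag{8}$$

The maps $\psi_t$ do not increase $\varrho$. So at most $m$ uses of (8) and one use of (7) give $\varrho(G\varphi_tz,\psi_tGz)\le11\delta$ for $t\le m\tau$. For $t=m\tau+s$ with $s>0$,
$$\varrho(G\varphi_tz,\psi_tGz)\le\varrho(G\varphi_{m\tau}\varphi_sz,\psi_{m\tau}G\varphi_sz)+\varrho_{m\tau}(G\varphi_sz,\psi_sGz)\le12\delta.$$
This proves Proposition 2.2, and hence Theorem 2.1. ∎

## 5. Linearizing a contracting skew product

Assume in addition that $T_t$ is analytic on $X$, with generator $L$. Assume also that it is the restriction of a $C_0$-semigroup on a Banach space $Y\supset X$ with
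$$\|T_t\|_{Y\to X}\le C_0t^{-\alpha}e^{-ct},\qquad0\le\alpha<1.$$

A **$\rho$-forced curve** is a curve
$$x(t)=T_tx_0+\int_0^tT_{t-s}f(s)\,ds,$$
where $x_0\in\hat X$ and $f$ is strongly measurable with $\|f\|_Y\le\rho$. The integral has $X$-norm at most $C_1\rho$, where $C_1=C_0\int_0^\infty t^{-\alpha}e^{-ct}dt$.

**Lemma 5.1.** *For all $\rho,R>0$ there is a box $P$ such that $P^\circ$ contains $\{\|x\|<R\}$ and every $\rho$-forced curve starting in $P$ lies in $P^\circ$ for all $t>0$.*

*Proof.* Choose finite-dimensional subspaces $E_1\subset E_2\subset\cdots$ of $X$ with dense union. Since $T_2$ is injective, there are $\Lambda_j\in\mathcal L(X,E_j)$ with $\Lambda_jT_2=\mathrm{id}$ on $E_j$. Put
$$Q_0=T_1,\qquad Q_j=T_{1/j}(1-\Lambda_jT_2)\quad(j\ge1),\qquad p_j(x)=\|Q_jx\|/R_j.$$
The positive constants $R_j$ are chosen below, subject to $R_j\ge(j+1)R\|Q_j\|_{\mathcal L(X)}$.

Then $p_j(x)\le\|x\|/((j+1)R)$, so $P^\circ$ is open and contains the required ball. Also $E_\infty\supset\bigcup_jE_j$. Each map $T_{1/j}=Q_j+T_{1/j}\Lambda_jT_1Q_0$ is bounded on $P$, so $P$ is compact. Thus $P$ is a box.

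For invariance it suffices to show that, along a $\rho$-forced curve starting in $P$,
$$Q_jx(t)=T_tQ_jx_0+\int_0^tT_{t-s}f_j(s)\,ds\quad\text{with }\sup_s\|f_j(s)\|_X<cR_j.\tag{9}$$
Indeed, (9) gives $\|Q_jx(t)\|<R_j$ for $t>0$.

For $j=0$ we have $f_0=T_1f$, and we choose $R_0$ large.

For $j\ge1$, note that $T_2x(t)$ is Lipschitz. Its derivative $LT_1\,T_1x(t)+T_2f(t)$ is bounded in terms of $R_0$ and $\rho$. Hence $a(t)=T_{1/j}\Lambda_jT_2x(t)$ is a bounded Lipschitz curve in a fixed finite-dimensional subspace of the domain of $L$ in $X$. The identity in (9) holds with
$$f_j=T_{1/j}f-(a'-La).$$
This is bounded in terms of $j$, $R_0$ and $\rho$ only, so we can choose $R_j$ large enough. ∎

Let $f:\Xi\times X\to Y$ be bounded, continuous, and uniformly Lipschitz in $x$. Let $\Phi$ be the semiflow on $\Xi\times X$ over $\vartheta$ defined by
$$x'=Lx+f(\vartheta_t\xi,x).\tag{10}$$
Let $\beta$ be the distance function to a bounded subset of $X$ containing $0$. Let $D=\{\beta<b\}$, where $b>0$.

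**Proposition 5.2.** *Assume the following.*

1. *$\beta(x(t))\le e^{-ct}\beta(x(0))$ along all solutions of (10) and of $x'=Lx$.*
2. *Two orbits of $\Phi$ that stay in $\Omega\times D$ on $[0,T]$ and agree at time $T$ coincide.*
3. *$\|\Phi_t(\xi,x)-\Phi_t(\xi,x')\|\to0$ as $t\to\infty$, uniformly for $\xi\in\Omega$ and $x,x'\in D$.*

*Then there is a norm homeomorphism $h(\xi,x)=(\xi,x+y(\xi,x))$ of $\Omega\times D$ onto an open subset of $\Omega\times X$ such that $y$ has relatively compact range and*
$$h\Phi_t=(\vartheta_t\times T_t)h$$
*as long as the base orbit stays in $\Omega$.*

*Proof.* Take $\rho>0$ bounding $f$, and take $P$ from Lemma 5.1 with $R>\sup_D\|x\|+C_1\rho+1$. The semiflow $\psi_t=\vartheta_t\times T_t$ is admissible. We extend $\Phi|_{\Omega\times D}$ to an admissible semiflow by switching the nonlinearity off outside $D$. The cut-off is sharp in order to preserve backward uniqueness.

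For $x\in\hat X$, let
$$\sigma(x)=\inf\{t>0:\beta(T_tx)<b\}<\infty.$$
By assumption 1, for $t>0$ we have $t>\sigma(x)$ exactly when $\beta(T_tx)<b$, and $t<\sigma(x)$ exactly when $\beta(T_tx)>b$. Hence $\sigma$ is continuous on $\hat X$.

Define $\varphi_t(\xi,x)=(\vartheta_t\xi,x(t))$, where $x(t)=T_tx+r(t)$ and
$$r(t)=\int_0^tT_{t-s}\,\mathbf 1_{\{s>\sigma(x)\}}\,f\big(\vartheta_s\xi,T_sx+r(s)\big)\,ds.$$
The right side is a contraction on $C([0,T],X)$ with an exponentially weighted norm, uniformly in $(\xi,x)$. For fixed $r$, the forcing depends continuously on $(\xi,x)\in\Xi\times\hat X$ in $L^p(0,T;Y)$ for every finite $p$, by dominated convergence. By Hölder's inequality, the right side then depends continuously on $(\xi,x)$ in $C([0,T],X)$. So the fixed point does too, which proves (S1).

For $t\le\sigma(x)$ we have $x(t)=T_tx$. After that time, $x(t)$ solves (10). For $\sigma(x)<s<t$,
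$$\beta(x(t))\le e^{-c(t-s)}\big(b+\|r(s)\|\big).$$
Letting $s\downarrow\sigma(x)$ shows that $x(t)\in D$. Thus, for $t>0$, we have $x(t)\in D$ exactly when $t>\sigma(x)$. Consequently $\sigma(x(t))=(\sigma(x)-t)^+$, and the semiflow law follows by uniqueness.

Lemma 5.1 shows that $\varphi_t$ takes values in $M^\circ$ for $t>0$. Since $\sigma$ is bounded on $P$, assumption 3 gives (S3).

For injectivity, suppose that two orbits agree at a positive time. They have the same base orbit. Let $t_1$ be the first time at which they agree, and suppose $t_1>0$.

- If their common value lies in $\Omega\times D$, both are orbits of $\Phi$ in $\Omega\times D$ shortly before $t_1$. Assumption 2 then contradicts the minimality of $t_1$.
- Otherwise both are linear up to $t_1$, and injectivity of $T_{t_1}$ gives a contradiction.

So $\varphi$ is admissible. Also $\operatorname{dist}(\varphi,\psi)\le C_1\rho$.

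Theorem 2.1 gives a conjugacy $h\in\mathcal G$ with $\|h-\mathrm{id}\|\le C_1\rho+1$. The maps $h^{\pm1}-\mathrm{id}$ are continuous from the compact space $M$ to $X$. So they have compact range, and $h$ restricts to a norm homeomorphism of $\Omega\times(P\cap X)$.

The image of $\Omega\times D$ is relatively open in that set and lies in $\Omega\times\{\|x\|<R\}$. It is therefore open in $\Omega\times X$. Finally, $\varphi=\Phi$ on $\Omega\times D$. ∎

## 6. Proofs of Theorems A and B

We return to the notation of Section 1. By [He, Chapter 1], $-L$ is sectorial with compact resolvent and has the same fractional power space $X$. The semigroup $e^{tL}$ is analytic and compact on $X$, and analyticity makes it injective. Both model equations therefore have backward uniqueness, so (BU) is necessary.

For sufficiency we prove a slightly stronger statement.

**Theorem 6.1.** *There is $\ell_0=\ell_0(L)>0$ with the following property. The conjugacies of Theorems A and B exist whenever (BU) holds, $F(0)=0$, and $F$ has Lipschitz constant $\ell\le\ell_0$ near $0$.*

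*Proof.* Choose $c>0$ such that the stable spectrum lies in $\{\operatorname{Re}<-c\}$. Use on $X$ the equivalent norm
$$\max\Big(\|\Pi_0u\|,\ \sup_{t\ge0}e^{ct}\|e^{tL}\Pi_1u\|\Big).$$
Then $T_t=e^{tL}|_{X_1}$ and the spaces $X_1\subset\Pi_1Y$ satisfy the assumptions of Section 5.

Fix a closed ball of radius $R$ about $0$ in which (BU) and the Lipschitz bound hold. Compose $F$ with the radial retraction onto this ball. The new $F$ is bounded by $\ell R$ and is globally $2\ell$-Lipschitz. Let $S_t$ be its semiflow. Every smallness condition on $\ell$ below is independent of $R$.

*Invariant manifold and foliation.* For small $\ell$ we have the following standard facts [CLL, CHT].

**(M)** There is $w:X_0\to X$ with $\Pi_0w=\mathrm{id}$, $w(0)=0$ and $\operatorname{Lip}(\Pi_1w)\le\frac14$, such that $S_tw=w\vartheta_t$. Here $\vartheta$ is the flow of $\xi'=L\xi+\Pi_0F(w(\xi))$.

**(F)** There is a continuous map $\lambda:X\times X_1\to X_0$, which is $\frac14$-Lipschitz in its second variable, such that the leaf
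$$\Big\{\tilde u:\sup_{t\ge0}e^{ct/2}\|S_t\tilde u-S_tu\|<\infty\Big\}$$
equals $\{\lambda(u,x)+x:x\in X_1\}$. On this leaf,
$$\|S_t\tilde u-S_tu\|\le2e^{-ct/2}\|\Pi_1(\tilde u-u)\|.$$

We recall the proof. Let $\mathsf G(t)=e^{tL}\Pi_1$ for $t>0$ and $\mathsf G(t)=-e^{tL}\Pi_0$ for $t<0$. Then $e^{at}\|\mathsf G(t)\|_{Y\to X}$ is integrable for $0<a<c$. Consider the equations
$$v(t)=e^{tL}\xi+\int_{-\infty}^0\mathsf G(t-s)F(v(s))\,ds\qquad(t\le0),$$
$$v(t)=e^{tL}(x-\Pi_1u)+\int_0^\infty\mathsf G(t-s)\big[F(S_su+v(s))-F(S_su)\big]ds\qquad(t\ge0).$$
Among curves with finite norm $\sup e^{ct/2}\|v(t)\|$, the first characterizes backward solutions with $\Pi_0v(0)=\xi$. The second characterizes differences $S_t\tilde u-S_tu$ with $\Pi_1\tilde u=x$.

Both right sides are contractions in this norm, with constant $O(\ell)$. Setting $w(\xi)=v(0)$ in the first case and $\lambda(u,x)=\Pi_0(u+v(0))$ in the second gives the invariance and the estimates. The second map is also a contraction for the weight $e^{ct/4}$. In that norm, its value at a fixed curve $v=O(e^{-ct/2})$ depends continuously on $u$. This gives the continuity of $\lambda$.

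*Straightening the leaves.* The leaf of $u$ contains $w(\xi)$ exactly when $\xi=\lambda(u,\Pi_1w(\xi))$. This contraction has a unique fixed point $\xi(u)$, continuous in $u$. Hence $J(u)=(\xi(u),\Pi_1u)$ is a homeomorphism $X\to X_0\times X_1$, with inverse
$$J^{-1}(\xi,x)=\lambda(w(\xi),x)+x.$$
Since $S_t$ maps leaves into leaves, $\Phi=JSJ^{-1}$ is the skew product (10) over $\Xi=X_0$, with $f=\Pi_1F\circ J^{-1}$. This $f$ is continuous, uniformly Lipschitz in $x$, and bounded by $\rho=\|\Pi_1\|_{\mathcal L(Y)}\ell R$.

*Applying Proposition 5.2.* Let $\mathcal K\subset X_1$ be the set of all values of $\rho$-forced curves starting at $0$. For small $\ell$ it lies in the ball of radius $R/2$. Put
$$\beta=\operatorname{dist}(\cdot,\mathcal K),\qquad D=\{\beta<R/2\},\qquad\Omega=\{\|\xi\|\le R/2\}.$$

By concatenation, a $\rho$-forced curve that starts in $\mathcal K$ stays in $\mathcal K$. Comparing two curves with the same forcing therefore gives assumption 1. Assumption 3 follows from (F).

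For $(\xi,x)\in\Omega\times D$ we have $\|x\|<R$ and
$$\|\lambda(w(\xi),x)\|\le\|\xi\|+\tfrac14\|x-\Pi_1w(\xi)\|<R.$$
So $J^{-1}(\Omega\times D)$ lies in the ball where the equation is unchanged, and (BU) gives assumption 2.

Let $h$ be the resulting homeomorphism, and put
$$H=h\circ J\quad\text{on }U=J^{-1}(\operatorname{int}\Omega\times D).$$
Then $H$ is a homeomorphism onto an open set, and it takes solutions to orbits of $\vartheta_t\times T_t$. The converse holds because $h$ is injective and $D$ is positively invariant. The only fixed point of $T_t$ is $0$, so $H(0)=0$.

The map $J-\mathrm{id}$ takes values in $X_0$ and is bounded on $U$. Hence $H-\mathrm{id}$ has relatively compact range. If $X_0=0$, then $U=D$ and $H(U)$ are positively invariant. This proves Theorem B.

In the hyperbolic case, the equation on $X_0$ is a bounded perturbation, with small Lipschitz constant, of a finite-dimensional linear source. The classical Hartman–Grobman theorem in its Lipschitz form [Pa] conjugates it to $\xi'=L\xi$. Composing the two conjugacies proves Theorem A. ∎

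## 7. Applications

*Proof of Corollary C.* If $F$ is real analytic, solutions are analytic in $t>0$ [He, §3.4]. Two solutions that agree at time $T$ agree shortly after $T$. By analyticity they agree on $(0,T]$, and by continuity they agree at $0$. So (BU) holds.

For item 1, let $A$ be the Stokes operator, including the viscosity. Take $X=D(A^{1/2})$, $Y=D(A^{1/4})^*$ and $\alpha=3/4$. We have $H^1\subset L^6$, and interpolation gives $D(A^{1/4})\subset L^3$. The estimate
$$\Big|\int(u\cdot\nabla v)\cdot\phi\Big|\le\|u\|_{L^6}\|\nabla v\|_{L^2}\|\phi\|_{L^3}$$
shows that the convection term $B$ is a bounded bilinear map $X\times X\to Y$. At a steady state $u_*$, the equation has the form (1), with
$$Lu=-Au-B(u_*,u)-B(u,u_*),\qquad F(u)=-B(u,u).$$
This $F$ is analytic.

For item 2, multiplication maps $H^s\times H^s$ to $H^q$ whenever $s>0$, $q\le s$ and $q<2s-n/2$. If $s>n/2-1$, we can take $q>s-1$. Then $B$ maps $H^s\times H^s$ to $H^{q-1}=H^{s-2\alpha}$ with $\alpha<1$, and the same argument applies.

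For item 3, take $Y=L^p$ with $p>n$ and $1+n/p<2\alpha<2$. Then $X$ embeds in $C^1$, so the nonlinearity is $C^1$ from $X$ to $Y$. The difference $v$ of two solutions near the equilibrium satisfies
$$\|v_t-\mathsf D\Delta v\|_{L^2}\le C\|v\|_{H^1}.$$
Now use the classical backward uniqueness theorem [BT]: if $A_0\ge0$ is self-adjoint, and a strong solution of $\|v'+A_0v\|\le C\|(1+A_0)^{1/2}v\|$ vanishes at time $T$, then it vanishes at all earlier times. This gives (BU). ∎

*Proof of Corollary D.* By Theorem A it suffices to compare the linear equations, with operators $L$ and $L'$.

For a hyperbolic linear equation, consider the points that have a solution on $(-\infty,0]$ staying in a given bounded neighbourhood of $0$. They form a neighbourhood of $0$ in $X_0$. So $\dim X_0$ is invariant under local conjugacy.

Conversely, suppose that the indices agree. Apply Theorem 6.1 to small linear perturbations, for which (BU) is automatic. It shows that the local conjugacy class is constant along continuous paths of hyperbolic operators in $-A+\mathcal L(X,Y)$.

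We first make the spectral projections equal. Let
$$D'=\{\ell\in Y^*:\ell\circ A\text{ is bounded for the norm of }X\}.$$
The spaces $D(A)$ and $D'$ separate each other. Both $\Pi_0$ and $\Pi_0'$ are finite sums of operators $e\otimes\ell$ with $e\in D(A)$ and $\ell\in D'$.

Enlarge the spans of these vectors and functionals to finite-dimensional spaces $E\subset D(A)$ and $E^\sharp\subset D'$ in perfect duality. Both projections vanish on the common kernel of $E^\sharp$, and they have equal rank on $E$. Hence $W\Pi_0'W^{-1}=\Pi_0$ for some $W$ with $W^{\pm1}-1\in E\otimes E^\sharp$. The operator $WL'W^{-1}$ again lies in $-A+\mathcal L(X,Y)$. So we may assume $\Pi_0'=\Pi_0$.

Linear sources of equal finite dimension are conjugate, so $L'$ is conjugate to $L''=L\Pi_0+L'\Pi_1$. For large $a>0$, the polygonal path through
$$L,\qquad L-a\Pi_1,\qquad L''-a\Pi_1,\qquad L''$$
consists of hyperbolic operators. Hence $L$ and $L'$ are locally conjugate. ∎

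*Proof of Theorem E.* Apply Proposition 5.2 with $\Xi$ a point, $X=V$ normed by $\|\nabla u\|_{L^2}$, and $Y$ the corresponding space of $H^{-1/2}$ fields. Take
$$T_t=e^{\nu t\Delta},\qquad\beta(u)=\|u\|,\qquad f(u)=-\min(1,b/\|u\|)^2B(u,u).$$
This $f$ is bounded and Lipschitz, and it equals the Navier–Stokes nonlinearity on $D=\{\|u\|<b\}$.

Solutions are strong for $t>0$, and on $\mathbb T^2$ we have $\langle B(u,u),\Delta u\rangle=0$. Hence $\|u(t)\|\le e^{-\nu\lambda_1t}\|u(0)\|$, where $\lambda_1$ is the first eigenvalue of $-\Delta$ on $V$. This gives assumptions 1 and 3 with $c=\nu\lambda_1$. Assumption 2 follows from analyticity in time, as in Corollary C. ∎
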